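\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\sym}{{\rm sym}}
\newcommand{\diag}{{\rm diag}}

\begin{document}

\title[The Symmetric Ninth Power]
{On the Poles of the Symmetric Ninth Power $L$--function on $GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{S:0}

This Note contains three theorems about the symmetric ninth power of a cusp
form on $GL(2)$. We fix an arbitrary number field $F$, and write $q_v$ for
the norm of a finite place $v$. Let $\pi$ be a unitary cuspidal automorphic
representation of $GL_2(\mathbb{A}_F)$ with central character $\omega$. By a
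\emph{character} we mean a unitary idele class character. The letter $S$
stands for a finite set of places containing the archimedean ones and those
where the data at hand ramify, and $L^S$ is the Euler product over
$v\notin S$.

The representations $\sym^m(\pi)$ are automorphic for $m\le4$ (\cite{GJ},
\cite{KS2}, \cite{K2}). We assume throughout that $\sym^4(\pi)$ is cuspidal.
By \cite{KS3}, this means that $\pi$ is not dihedral, tetrahedral or
octahedral, and it implies that $\sym^2(\pi)$ and $\sym^3(\pi)$ are cuspidal.

\medskip

For such a general $\pi$, the ninth power is the last one which the
Langlands--Shahidi method reaches. Kim and Shahidi (\cite{KS3}) obtained the
meromorphic continuation of $L^S(s,\sym^9(\pi))$ from an Eisenstein series on
$E_8$, but their result allows a simple pole or a simple zero at $s=1$. The
powers up to the eighth occur in Rankin--Selberg products of cusp forms, and
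so can be analyzed at $s=1$. The ninth power does not occur in any known such
product, and its Euler product is not even known to converge for $\Re(s)>1$.

\bigskip

Our main result rules out the pole.

\begin{main} \label{TM:A}
Let $\pi$ be as above.

\textnormal{(1)} For every character $\chi$, the function
$L^S(s,\sym^9(\pi)\otimes\chi)$ is holomorphic on $\Re(s)\ge1$.

\textnormal{(2)} There is at most one character $\chi$ such that
$L^S(1,\sym^9(\pi)\otimes\chi)=0$. If it exists, then $\chi^2\omega^9=1$ and
the zero is simple.
\end{main}

\bigskip

Since $\chi$ may be multiplied by $|\cdot|^{it}$, part (2) concerns the whole
line $\Re(s)=1$. Part (1) settles the question of poles. The question of zeros
is not completely settled: we cannot exclude the one exceptional character in
(2), and we make no claim about zeros in $\Re(s)>1$.

For holomorphic newforms of weight at least $2$, all symmetric powers are
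automorphic (\cite{NT}), and much more than Theorem~\ref{TM:A} is known. The
point here is that nothing is assumed about $F$ or about the local components
of $\pi$. In particular the theorem applies to Maass forms.

\bigskip

A pole would produce a square integrable automorphic form on $E_8$, and hence
a unitary representation at each place. The idea of excluding poles in this
way is due to Kim (\cite{K1}), and Kim and Shahidi used it on $G_2$ for the
symmetric cube (\cite{KS1}). We prove the following \emph{unitarity
criterion}. The homomorphism $\varphi:SL_2(\mathbb{C})\to E_8(\mathbb{C})$ and
the cocharacter $\lambda$ in it are defined in Section~\ref{S:1}.

\begin{main} \label{TM:B}
Let $k$ be a $p$--adic field whose residue field has $q$ elements. Let
$\alpha\in\mathbb{C}$ with $|\alpha|=1$, and let $s\ge1$ be real. Assume that
the irreducible unramified representation of $E_8(k)$ with Satake parameter
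\[
 \varphi(\diag(\alpha,\alpha^{-1}))\,\lambda(q^{s})
\]
is unitarizable. Then $\alpha$ is a root of unity of order at most $5$.
\end{main}

\bigskip

So a pole would confine the tempered Hecke eigenvalues to six values, and we
will see that this contradicts their first six moments. Theorem~\ref{TM:B} is
proved in Section~\ref{S:2}, and Theorem~\ref{TM:A} in Section~\ref{S:3}.

\bigskip

Now suppose that $\omega=1$, and let $a_v\in\mathbb{R}$ be the trace of the
Satake parameter of $\pi_v$. Serre (\cite{Se}) showed how information on
finitely many symmetric powers at $s=1$ forces $a_v$ to take large values of
each sign, when $\pi$ satisfies the Ramanujan conjecture. By this method Kim
and Shahidi (\cite{KS3}) reached the constant $2\cos(2\pi/11)=1.68\ldots$.
Walji (\cite{W}) obtained smaller constants without the Ramanujan conjecture.
In Section~\ref{S:4} we improve these results on the negative side.

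\begin{main} \label{TM:C}
Assume that $\omega=1$. Let $\varepsilon>0$, and let $T$ be the set of
$v\notin S$ with $a_v<-\sqrt3+\varepsilon$.

\textnormal{(1)} The set $T$ is infinite. In fact
$\sum_{v\in T}q_v^{-1/64}=\infty$.

\textnormal{(2)} If $\pi_v$ is tempered for all $v\notin S$, then $T$ has
positive lower Dirichlet density.
\end{main}

\bigskip

\emph{Remark.} The first nine moments cannot give more than $\sqrt3$. Indeed,
the five point Gauss quadrature for the Sato--Tate measure is supported on
$\{0,\pm1,\pm\sqrt3\}$ and is exact up to degree $9$.

\bigskip

\section[Structure Theory]{Structure Theory for an $SL(2)$ in $E_8$}
\label{S:1}

Let $\widehat G=E_8(\mathbb{C})$. It contains a subgroup
$(SL(V)\times SL(W))/\mu_5$ with $\dim V=\dim W=5$, under which
\begin{align*}
 \mathfrak{e}_8={}&\mathfrak{sl}(V)\oplus\mathfrak{sl}(W)
 \oplus(\Lambda^2V\otimes W)\oplus(\Lambda^4V\otimes\Lambda^2W)\\
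 &\oplus(V\otimes\Lambda^3W)\oplus(\Lambda^3V\otimes\Lambda^4W).
\end{align*}
Let $\widehat T$ be the image of the diagonal torus. We give
$X_*(\widehat T)\otimes\mathbb{R}$ the Weyl invariant norm for which the
coroots have squared length $2$.

Write $W=U\oplus\mathbb{C}$ with $\dim U=4$, and embed $GL(U)$ in $SL(W)$ by
$g\mapsto\diag(g,\det g^{-1})$. The image $\widehat M$ of
$SL(V)\times GL(U)$ is a Levi subgroup of type $A_4\times A_3$. It is the
centralizer of the cocharacter
\[
 \lambda(z)=\diag(z,z,z,z,z^{-4})\in SL(W).
\]
The coroots of $SL(W)$ are coroots of $\widehat G$, so
\begin{equation} \label{EQ:norm}
 \|\lambda\|^2=1+1+1+1+16=20.
\end{equation}
Let $r_j$ be the representation of $\widehat M$ on the subspace of
$\mathfrak{e}_8$ where $\lambda(z)$ acts by $z^j$. Then $r_{-j}$ is dual to
$r_j$, and $r_j=0$ for $j>5$. Finally, define
\[
 \varphi:SL_2(\mathbb{C})\to\widehat M,\qquad
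 \varphi(g)=(\sym^4(g),\sym^3(g)).
\]
Table~\ref{TA:101} lists the $r_j$, as read off from the decomposition above.
Its last column, in which $R_m=\sym^m(\mathbb{C}^2)$, follows from the
Clebsch--Gordan formula together with $\Lambda^2R_4=R_6+R_2$ and
$\Lambda^2R_3=R_4+R_0$.

\begin{table}[h]
\caption{The grading of $\mathfrak{e}_8$ by $\lambda$.}
\label{TA:101}
\begin{tabular}{|c|c|c|l|}
\hline
$j$ & $r_j$ & $\dim$ & $r_j\circ\varphi$\\ \hline
$0$ & $\mathfrak{sl}(V)\oplus\mathfrak{gl}(U)$ & $40$ &
 $R_8+2R_6+2R_4+2R_2+R_0$\\ \hline
$1$ & $\Lambda^2V\otimes U$ & $40$ & $R_9+R_7+2R_5+2R_3+R_1$\\ \hline
$2$ & $\Lambda^4V\otimes\Lambda^2U$ & $30$ & $R_8+R_6+2R_4+R_2+R_0$\\ \hline
$3$ & $V\otimes\Lambda^3U$ & $20$ & $R_7+R_5+R_3+R_1$\\ \hline
$4$ & $\Lambda^3V\otimes\det U$ & $10$ & $R_6+R_2$\\ \hline
$5$ & $U\otimes\det U$ & $4$ & $R_3$\\ \hline
\end{tabular}
\end{table}

For $t\in\widehat T$, let $\Phi_t$ be the system of those roots of
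$\widehat G$ which are trivial on $t$. Let $\rho_t$ be half the sum of the
coroots of a positive system in $\Phi_t$.

\begin{proposition} \label{T:101}
Let $t=\varphi(\diag(\alpha,\alpha^{-1}))$, where $\alpha^m\ne1$ for
$1\le m\le5$. Then $\Phi_t$ has at most $17$ positive roots.
\end{proposition}

\begin{proof}
We add up the rows of Table~\ref{TA:101}, counting those with $j>0$ twice.
This gives
\begin{align*}
 \mathfrak{e}_8={}&3R_8+6R_6+6R_4+6R_2+3R_0\\
 &+2R_9+4R_7+6R_5+8R_3+4R_1.
\end{align*}
So the weight $0$ of $SL_2(\mathbb{C})$ has multiplicity $24$. The Cartan
subalgebra accounts for $8$ of these, which leaves $8$ pairs of opposite
roots. The weights $6,7,8,9$ have multiplicities $9,6,3,2$, and there is no
larger weight.

A root of weight $n$ lies in $\Phi_t$ if and only if $\alpha^n=1$. By our
assumption, at most one $n$ with $1\le n\le9$ has this property, and it
satisfies $n\ge6$. Hence $\Phi_t$ has at most $8+9$ pairs of opposite roots.
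\end{proof}

\begin{corollary} \label{T:102}
For $t$ as in Proposition~\ref{T:101}, we have $\|\rho_t\|<\|\lambda\|$.
\end{corollary}

\begin{proof}
An irreducible simply laced root system of rank $\ell$ and Coxeter number $h$
has $N=\ell h/2$ positive roots. By the formula of Freudenthal and de Vries,
its Weyl vector has squared length
\[
 \frac{\ell h(h+1)}{12}=\frac{N(h+1)}{6}.
\]
The systems with $N\le17$ are $A_1,\dots,A_5$ and $D_4$, and all of them have
$h\le6$. Summing over the components of $\Phi_t$, which are mutually
orthogonal, we find
\[
 \|\rho_t\|^2\le\frac{17\cdot7}{6}=\frac{119}{6}<20.
\]
Now compare with \eqref{EQ:norm}.
\end{proof}

\bigskip

\section[Unitarity Criterion]{Unitarity Criterion}
\label{S:2}

In this section $k$ is a $p$--adic field whose residue field has $q$ elements,
and $G$ is the split group of type $E_8$. For
$\nu\in X_*(\widehat T)\otimes\mathbb{R}$ we write $q^\nu$ for the
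corresponding element of $\widehat T$. Since $\widehat G$ is simply connected,
the centralizer of any $t\in\widehat T$ is a connected reductive group with
root system $\Phi_t$. Let $H_t$ be the split group over $k$ which is dual to
this centralizer.

We need the reduction to real infinitesimal character (\cite{BM1},
\cite{BM2}) and the description of the bounded spherical functions
(\cite{M}).

\begin{lemma} \label{T:201}
\textnormal{\bf (Barbasch--Moy, Macdonald)}
Let $t$ lie in the maximal compact subgroup of $\widehat T$, and let
$\nu\in X_*(\widehat T)\otimes\mathbb{R}$.

\textnormal{(1)} The irreducible unramified representation of $G(k)$ with
Satake parameter $tq^\nu$ is unitarizable if and only if the irreducible
unramified representation of $H_t(k)$ with Satake parameter $q^\nu$ is
unitarizable.

\textnormal{(2)} The spherical function on $H_t(k)$ with parameter $q^\nu$ is
bounded if and only if $\nu$ lies in the convex hull of the orbit of $\rho_t$
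under the Weyl group of $\Phi_t$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{TM:B}]
Put $t=\varphi(\diag(\alpha,\alpha^{-1}))$ and $\nu=s\lambda$. The element $t$
is compact because $|\alpha|=1$. Matrix coefficients of unitary
representations are bounded, so Lemma~\ref{T:201} shows that $\nu$ is a convex
combination of vectors of length $\|\rho_t\|$. Therefore
\[
 \|\lambda\|\le\|s\lambda\|\le\|\rho_t\|.
\]
By Corollary~\ref{T:102}, $\alpha^m=1$ for some $m$ with $1\le m\le5$.
\end{proof}

\bigskip

\section[Holomorphy]{Holomorphy of $L^S(s,\sym^9(\pi)\otimes\chi)$}
\label{S:3}

We first fix a normalization which absorbs the twist. Put
\[
 A^m=A^m(\pi)=\sym^m(\pi)\otimes\omega^{-\lfloor m/2\rfloor}.
\]
For $m\ge5$ this is only a collection of local parameters. Twisting $\pi$ by
$\chi$ leaves $A^m$ unchanged if $m$ is even, and twists it by $\chi$ if $m$
is odd. In particular
\begin{equation} \label{EQ:twist}
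 \sym^9(\pi)\otimes\chi=A^9(\pi\otimes\omega^4\chi),
\end{equation}
and $\pi\otimes\omega^4\chi$ has central character $\chi^2\omega^9$.

For $v\notin S$, let $\chi(v)$ be the value of $\chi$ at a uniformizer. Write
the Satake parameter of $\pi_v$ as $z_v\,\diag(\alpha_v,\alpha_v^{-1})$ with
$z_v^2=\omega(v)$, taking $z_v=1$ whenever $\omega(v)=1$. Put
\[
 a_v=\alpha_v+\alpha_v^{-1},\qquad b_v=\max(|\alpha_v|,|\alpha_v|^{-1}).
\]
As $\pi_v$ is unitary, either $|\alpha_v|=1$ or $\alpha_v$ is real. So $a_v$
is real, and $|a_v|>2$ if $\pi_v$ is not tempered. By Kim--Sarnak (\cite{K2})
and Blomer--Brumley (\cite{BB}),
\begin{equation} \label{EQ:bound}
 b_v\le q_v^{7/64}.
\end{equation}
Hence for $m\le9$ the unramified Euler factors of $A^m\otimes\chi$ have no
poles on $\Re(s)\ge1$, and we are free to enlarge $S$.

Let $X_m$ be the monic polynomial of degree $m$ such that
$X_m(\alpha+\alpha^{-1})$ is the trace of $\diag(\alpha,\alpha^{-1})$ on
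$R_m$. The $X_m$ are orthonormal for the Sato--Tate measure
\[
 \mu(P)=\frac1{2\pi}\int_{-2}^2P(x)\sqrt{4-x^2}\,dx.
\]
The trace of $A^m$ at $v$, which we call $a_m(v)$, is $X_m(a_v)$ for even $m$
and $z_vX_m(a_v)$ for odd $m$. All estimates below are for real $s\to1^+$.

\medskip

The next lemma is essentially in \cite{KS3}.

\begin{lemma} \label{T:301}
Let $\chi$ be a character. Suppose that $1\le m\le7$, or that $m=8$ and
$\chi=1$. Then $L^S(s,A^m\otimes\chi)$ converges absolutely for $\Re(s)>1$,
and is holomorphic and nonzero on $\Re(s)\ge1$. Moreover
\[
 \sum_{v\notin S}a_m(v)\chi(v)q_v^{-s}=O(1).
\]
\end{lemma}

\begin{proof}
Let $\sigma$ and $\tau$ be unitary cuspidal representations of general linear
groups. By \cite{JS} and \cite{Sh1}, $L^S(s,\sigma\times\tau)$ converges
absolutely for $\Re(s)>1$ and has no zero on $\Re(s)=1$. It has a pole at
$1+it$ if and only if $\tau\otimes|\cdot|^{it}\cong\tilde\sigma$, and such a
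pole is simple.

Taking $\sigma=\tau=A^4$ and using $b_v^8\ll1+X_4(a_v)^2$, we see that
$\sum_vb_v^8q_v^{-s}$ converges for $s>1$. By \eqref{EQ:bound},
\[
 \sum_v\sum_{n\ge2}b_v^{8n}q_v^{-n}\ll\sum_vb_v^8q_v^{-9/8}<\infty.
\]
This proves the absolute convergence. It also shows that the sum in the lemma
differs from $\log L^S(s,A^m\otimes\chi)$ by $O(1)$.

It remains to see that there is no zero or pole on $\Re(s)=1$. For $m\le4$
this holds because $A^m$ is cuspidal. For $m=5,6,7,8$ it follows in turn from
the following identities between local parameters:
\begin{align*}
 A^4\otimes A^1&=A^5+A^3,\\
 A^4\otimes A^2&=A^6+A^4+A^2,\\
 A^4\otimes A^3&=A^7+A^5+A^3+A^1,\\
 A^4\otimes A^4&=A^8+A^6+A^4+A^2+1.
\end{align*}
In the first three lines the two factors on the left have different degrees,
so there is no pole. In the last line the only pole is the simple one at
$s=1$, and it is accounted for by $\zeta_F^S(s)$.
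\end{proof}

\begin{corollary} \label{T:302}
Let $\eta$ be a character of finite order $n$, and let $P$ be a polynomial of
degree at most $7$. Assume that $P$ is even or that $\eta=\omega$. Then
\[
 \sum_{v\notin S,\ \eta(v)=1}P(a_v)q_v^{-s}
 =\frac{\mu(P)}{n}\log\frac1{s-1}+O(1).
\]
\end{corollary}

\begin{proof}
Write $P=\mu(P)+\sum_{m=1}^7c_mX_m$. Under either assumption,
$P(a_v)=\mu(P)+\sum c_ma_m(v)$ whenever $\eta(v)=1$. Detect the condition
$\eta(v)=1$ by $n^{-1}\sum_{i=0}^{n-1}\eta^i(v)$, and apply
Lemma~\ref{T:301}.
\end{proof}

\begin{lemma} \label{T:303}
If $A^4\otimes\eta\cong A^4$ for a character $\eta$, then $\eta=1$.
\end{lemma}

\begin{proof}
Suppose $\eta\ne1$. Comparing central characters, we find that $\eta$ has
order $5$. By \cite{AC}, $A^4$ is induced from a character of the
corresponding cyclic quintic extension. Hence $|a_v|\le2$ for all
$v\notin S$. Also $X_4(a_v)=0$ whenever $\eta(v)\ne1$.

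The even polynomial $P=X_4^2+(4-x^2)X_3^2$ has degree at most $6$, and
$P\ge X_4^2$ on $[-2,2]$. Since $xX_3=X_4+X_2$, we have $\mu(P)=1+4-2=3$.
Lemma~\ref{T:301} and Corollary~\ref{T:302} now give
\[
 \log\frac1{s-1}+O(1)=\sum_{v\notin S}X_4(a_v)^2q_v^{-s}
 \le\frac35\log\frac1{s-1}+O(1),
\]
which is absurd.
\end{proof}

\bigskip

We now bring in the Eisenstein series used in \cite{KS3}. Let $G$ be the split
group of type $E_8$ over $F$, and let $M$ be the maximal Levi subgroup dual to
$\widehat M$. The isogeny $SL(V)\times GL(U)\to\widehat M$ is dual to an
isogeny $M\to PGL(5)\times GL(4)$. Pull back the cusp forms in the outer tensor
product of $A^4$ and $A^3$ to $M(\mathbb{A}_F)$, and let $\xi$ be an
irreducible, globally generic constituent. It is unitary and cuspidal. After
enlarging $S$, the Satake parameter $t_v$ of $\xi_v$ for $v\notin S$ is the
image of the parameter of $(A^4,A^3)$. In particular
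\begin{equation} \label{EQ:tv}
 t_v=\varphi(\diag(\alpha_v,\alpha_v^{-1}))\qquad\text{if }\omega(v)=1.
\end{equation}

Put $L_j(s)=L^S(s,\xi,r_j)$. The central character of $A^3$ is $\omega^2$, so
Table~\ref{TA:101} gives
\begin{equation} \label{EQ:Lj}
\begin{aligned}
 L_1(s)&=L^S(s,A^9)L^S(s,A^7)L^S(s,A^5)^2L^S(s,A^3)^2L^S(s,A^1),\\
 L_2(s)&=L^S(s,A^4\times(A^4\otimes\omega))\,L^S(s,A^4\otimes\omega),\\
 L_3(s)&=L^S(s,A^4\times(A^3\otimes\omega)),\\
 L_4(s)&=L^S(s,A^6\otimes\omega^2)\,L^S(s,A^2\otimes\omega^2),\\
 L_5(s)&=L^S(s,A^3\otimes\omega^2).
\end{aligned}
\end{equation}
By \eqref{EQ:bound}, all five Euler products converge absolutely for
$\Re(s)>1+63/64$. By Lemma~\ref{T:301}, the functions $L_1(s)$ and
$L^S(s,A^9)$ have the same order at each point of $\Re(s)\ge1$.

Let $E(s,f)$ be the Eisenstein series attached to $\xi$, or to its
contragredient, according to one's convention. It is normalized so that
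$\Re(s)=0$ is the unitary axis, and so that for $f=\otimes f_v$ spherical
outside $S$ the intertwining operator in its constant term is
\begin{equation} \label{EQ:M}
 \prod_{j=1}^5\frac{L_j(js)}{L_j(1+js)}\cdot
 \bigotimes_{v\in S}M_v(s)f_v\otimes\bigotimes_{v\notin S}\tilde f_v.
\end{equation}
Here $M_v(s)$ is the local intertwining integral, and $\tilde f_v$ is the
normalized spherical vector (\cite{L}; this is the case $E_8$--$2$ of
\cite{Sh2}). The convention does not affect the conjugacy classes of the
Satake parameters in $\widehat G$, as $-1$ belongs to the Weyl group of $E_8$.
We recall what we need from the general theory. Part (1) is in
\cite[IV.3]{MW} (see also \cite{K1}), part (2) is in \cite{Sh2}, and part (3)
is \cite[Theorem 5.1]{Sh1}.

\begin{proposition} \label{T:304}
\textnormal{\bf (Langlands, Shahidi)}

\textnormal{(1)} If $E(s,f)$ has a pole at a real point $s_0>0$, then the pole
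is simple, the residue is square integrable, and $w\xi\cong\xi$. Here $w$ is
the nontrivial element of the relative Weyl group of $M$.

\textnormal{(2)} For every $s_0$ and every $v$, there is $f_v$ such that the
meromorphic function $M_v(s)f_v$ does not have a zero at $s_0$.

\textnormal{(3)} The $L_j$ are meromorphic on $\mathbb{C}$, and the product
$\prod_{j=1}^5L_j(1+js)$ has no zero on $\Re(s)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{TM:A} \textnormal{(1)}]
In view of \eqref{EQ:twist}, it is enough to treat $L^S(s,A^9(\pi))$ for every
$\pi$. Suppose that it has a pole at $s_0$ with $\Re(s_0)\ge1$. After twisting
$\pi$ by some $|\cdot|^{it}$, we may assume that $s_0$ is real.

Then $L_1$ has a pole at $s_0$. Every other $L$--function in \eqref{EQ:M} is
evaluated at a point $\ge2$, where it is finite and nonzero. By
Proposition~\ref{T:304} (2), there is $f$, spherical outside $S$, for which
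\eqref{EQ:M} has a pole at $s_0$. Hence so does $E(s,f)$. We draw two
conclusions from Proposition~\ref{T:304} (1).

First, $w\xi\cong\xi$. The element $w$ sends $\lambda$ to $-\lambda$, so it
inverts every algebraic character of $\widehat M$. The character $\det r_5$
takes the value $\omega(v)^{10}$ at $t_v$. Therefore $\omega^{20}=1$, and
$\omega$ has finite order, say $n$.

Second, the residue is a nonzero vector in
$L^2(G(F)\backslash G(\mathbb{A}_F))$. At each $v\notin S$ it is spherical,
and is a Hecke eigenvector with parameter $t_v\lambda(q_v^{-s_0})$. The
spherical function with this parameter is thus positive definite, so the
corresponding irreducible representation is unitarizable.

Suppose that $\omega(v)=1$ and $|\alpha_v|=1$. By \eqref{EQ:tv}, the parameter
is conjugate to its inverse
$\varphi(\diag(\alpha_v^{-1},\alpha_v))\lambda(q_v^{s_0})$. By
Theorem~\ref{TM:B}, $\alpha_v$ has order $1$, $2$, $3$, $4$ or $5$. So $a_v$
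is $2$, $-2$, $-1$, $0$, or a root of $x^2+x-1$. In other words, $a_v$ is a
root of
\[
 P(x)=(x^2-4)(x^2+x)(x^2+x-1).
\]
Suppose instead that $\omega(v)=1$ and $|\alpha_v|\ne1$. Then $|a_v|>2$, and
all three factors of $P(a_v)$ are positive. We conclude that
\[
 P(a_v)\ge0\qquad\text{for all }v\notin S\text{ with }\omega(v)=1.
\]

On the other hand, $P=(x^2-4)(x^4+2x^3-x)$, and the odd moments of $\mu$
vanish. Thus
\[
 \mu(P)=\mu(x^6)-4\mu(x^4)=5-8=-3.
\]
Corollary~\ref{T:302} with $\eta=\omega$ gives
\[
 \sum_{v\notin S,\ \omega(v)=1}P(a_v)q_v^{-s}=-\frac3n\log\frac1{s-1}+O(1).
\]
The right side is negative for $s$ close to $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM:A} \textnormal{(2)}]
By \eqref{EQ:Lj} and Lemma~\ref{T:301}, the functions $L_3$, $L_4$ and $L_5$
are holomorphic at $s=1$. By Lemma~\ref{T:303}, so is $L_2$ unless $\omega=1$,
and in that case it has a simple pole. Proposition~\ref{T:304} (3) at $s=0$
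therefore gives
\begin{equation} \label{EQ:ord}
 {\rm ord}_{s=1}L^S(s,A^9(\pi))\le
 \begin{cases}0&\text{if }\omega\ne1,\\ 1&\text{if }\omega=1.\end{cases}
\end{equation}
With \eqref{EQ:twist}, this proves everything except the uniqueness.

Suppose that $L^S(s,A^9(\pi))$ and $L^S(s,A^9(\pi\otimes\eta))$ both vanish at
$s=1$, where $\eta\ne1$. By \eqref{EQ:ord}, $\omega=\omega\eta^2=1$, so $\eta$
cuts out a quadratic extension $K/F$. Let $\pi_K$ be the base change of $\pi$.
It is cuspidal, since $\pi$ is not dihedral. The representation
$A^4(\pi_K)=A^4(\pi)_K$ is cuspidal as well, by \cite{AC} and
Lemma~\ref{T:303}. So \eqref{EQ:ord} applies to $\pi_K$. But
\[
 L^S(s,A^9(\pi_K))=L^S(s,A^9(\pi))\,L^S(s,A^9(\pi\otimes\eta))
\]
has a double zero at $s=1$, which is a contradiction.
\end{proof}

\bigskip

\section[Negative Eigenvalues]{Negative Hecke Eigenvalues}
\label{S:4}

We keep the notation of Section~\ref{S:3}, and now assume that $\omega=1$. We
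follow Serre's method (\cite{Se}) of testing the eigenvalues against a
polynomial. The absence of a pole bounds the ninth moment only from above,
which is why we obtain one sign. In place of the Ramanujan conjecture we use
the following lemma.

\begin{lemma} \label{T:401}
Let $T$ be a set of places outside $S$ with $\sum_{v\in T}q_v^{-1/64}<\infty$.
Assume that $a_v\ge-2$ for all $v\notin S\cup T$. Then the series
\[
 \sum_{v\notin S\cup T}X_9(a_v)q_v^{-s}
\]
converges for $s>1$, and is bounded above as $s\to1^+$.
\end{lemma}

\begin{proof}
Put $S'=S\cup T$. By \eqref{EQ:bound}, $b_v^9q_v^{-1}\le q_v^{-1/64}$. So the
product over $v\in T$ of the Euler factors of $A^9$ converges absolutely and
uniformly on $\Re(s)\ge1$, and is bounded away from zero there. By
Theorem~\ref{TM:A}, $L^{S'}(s,A^9)$ is holomorphic for $\Re(s)>1$ and bounded
as $s\to1^+$.

For $v\notin S'$, the number $\alpha_v$ either has absolute value $1$ or is
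real and positive. Hence $X_9(\alpha_v^n+\alpha_v^{-n})\ge-10$ for all
$n\ge1$. It follows that
\[
 D(s)=L^{S'}(s,A^9)\,\zeta_F^{S'}(s)^{10}
\]
has a logarithm given by a Dirichlet series with nonnegative coefficients. Let
$\sigma_0$ be the abscissa of convergence of that series, and suppose
$\sigma_0>1$. Then $D$ is holomorphic at $\sigma_0$, and $D(\sigma_0)\ge1$ by
continuity. So $\log D$ is holomorphic at $\sigma_0$, contrary to Landau's
theorem. Thus $\sigma_0\le1$.

Consequently the series for $\log L^{S'}(s,A^9)$ converges absolutely for
$s>1$, and
\[
 \sum_{v\notin S'}X_9(a_v)q_v^{-s}
 \le\log L^{S'}(s,A^9)+10\sum_v\sum_{n\ge2}q_v^{-n}.
\]
The right side is bounded above as $s\to1^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM:C}]
We have $X_5=x(x^2-1)(x^2-3)$. Put
\[
 Q(x)=\frac{X_5(x)}{x+\sqrt3},\qquad
 P(x)=(x+\sqrt3-\varepsilon)\,Q(x)^2=X_5Q-\varepsilon Q^2.
\]
Since $Q$ has degree $4$, it is orthogonal to $X_5$. So $\mu(P)=-\kappa$,
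where $\kappa=\varepsilon\mu(Q^2)>0$. As $P$ is monic of degree $9$, we can
write
\[
 P=X_9+\sum_{m=1}^8c_mX_m-\kappa.
\]
By the definition of $T$, we have $P(a_v)\ge0$ for $v\notin S\cup T$.

(1) Suppose that $\sum_{v\in T}q_v^{-1/64}<\infty$. By \eqref{EQ:bound}, the
places in $T$ contribute $O(1)$ to the sums in Lemma~\ref{T:301}. That lemma
and Lemma~\ref{T:401} give
\[
 0\le\sum_{v\notin S\cup T}P(a_v)q_v^{-s}\le-\kappa\log\frac1{s-1}+O(1),
\]
which is impossible.

(2) Let $B$ be the maximum of $|P|$ on $[-2,2]$. Now Lemma~\ref{T:401} applies
with the empty set in place of $T$, and we get
\[
 -B\sum_{v\in T}q_v^{-s}\le\sum_{v\notin S}P(a_v)q_v^{-s}
 \le-\kappa\log\frac1{s-1}+O(1).
\]
So the lower Dirichlet density of $T$ is at least $\kappa/B$.
\end{proof}

\begin{thebibliography}{BM2}

\bibitem[AC]{AC} J.~Arthur and L.~Clozel, \emph{Simple Algebras, Base Change,
and the Advanced Theory of the Trace Formula}, Ann. of Math. Studies
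\textbf{120}, Princeton Univ. Press, 1989.

\bibitem[BM1]{BM1} D.~Barbasch and A.~Moy, \emph{A unitarity criterion for
$p$-adic groups}, Invent. Math. \textbf{98} (1989), 19--37.

\bibitem[BM2]{BM2} D.~Barbasch and A.~Moy, \emph{Reduction to real
infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc.
\textbf{6} (1993), 611--635.

\bibitem[BB]{BB} V.~Blomer and F.~Brumley, \emph{On the Ramanujan conjecture
over number fields}, Ann. of Math. \textbf{174} (2011), 581--605.

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between
automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{11} (1978), 471--542.

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the
classification of automorphic representations I, II}, Amer. J. Math.
\textbf{103} (1981), 499--558 and 777--815.

\bibitem[K1]{K1} H.~Kim, \emph{Langlands--Shahidi method and poles of
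automorphic $L$-functions: application to exterior square $L$-functions},
Canad. J. Math. \textbf{51} (1999), 835--849.

\bibitem[K2]{K2} H.~Kim, \emph{Functoriality for the exterior square of $GL_4$
and the symmetric fourth of $GL_2$}, with appendices by D.~Ramakrishnan and by
H.~Kim and P.~Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem[KS1]{KS1} H.~Kim and F.~Shahidi, \emph{Symmetric cube $L$-functions
for $GL_2$ are entire}, Ann. of Math. \textbf{150} (1999), 645--662.

\bibitem[KS2]{KS2} H.~Kim and F.~Shahidi, \emph{Functorial products for
$GL_2\times GL_3$ and the symmetric cube for $GL_2$}, Ann. of Math.
\textbf{155} (2002), 837--893.

\bibitem[KS3]{KS3} H.~Kim and F.~Shahidi, \emph{Cuspidality of symmetric
powers with applications}, Duke Math. J. \textbf{112} (2002), 177--197.

\bibitem[L]{L} R.~P.~Langlands, \emph{Euler Products}, Yale Univ. Press, 1971.

\bibitem[M]{M} I.~G.~Macdonald, \emph{Spherical Functions on a Group of
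$p$-adic Type}, Publ. Ramanujan Inst. \textbf{2}, Madras, 1971.

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral
Decomposition and Eisenstein Series}, Cambridge Tracts in Math. \textbf{113},
Cambridge Univ. Press, 1995.

\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality
for holomorphic modular forms I, II}, Publ. Math. IH\'ES \textbf{134} (2021),
1--116 and 117--152.

\bibitem[Se]{Se} J.-P.~Serre, appendix to F.~Shahidi, \emph{Symmetric power
$L$-functions for $GL(2)$}, in: Elliptic Curves and Related Topics, CRM Proc.
Lecture Notes \textbf{4}, Amer. Math. Soc., 1994, 159--182.

\bibitem[Sh1]{Sh1} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math.
\textbf{103} (1981), 297--355.

\bibitem[Sh2]{Sh2} F.~Shahidi, \emph{On the Ramanujan conjecture and
finiteness of poles for certain $L$-functions}, Ann. of Math. \textbf{127}
(1988), 547--584.

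\bibitem[W]{W} N.~Walji, \emph{On the distribution of Hecke eigenvalues for
cuspidal automorphic representations for $GL(2)$}, Int. Math. Res. Not. (2018).

\end{thebibliography}

\end{document}
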